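\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\V{\mathbf V}
\def\one{\mathbf 1}
\def\G{\mathcal G}
\def\C{\mathcal C}
\def\B{\mathcal B}
\def\T{\mathcal T}
\def\N{\mathcal N}
\def\En{\mathcal E}
\def\A{\mathsf A}
\def\eps{\varepsilon}
\def\d{\mathrm d}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\avg}{avg}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\title[Sharp bounds for maximal directional singular integrals]{Sharp logarithmic bounds for the maximal directional Hilbert transform in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 42B20; Secondary: 42B25.}

\begin{document}

\begin{abstract}
Let $\V$ be any set of $N$ directions in the plane. We prove that the weak $(2,2)$ norm and the $L^p$ norms, $2<p<\infty$, of the maximal Hilbert transform along $\V$ are comparable to $\sqrt{\log N}$. For a general H\"ormander--Mikhlin multiplier we obtain the upper bound $\sqrt{\log N\log\log N}$ in the same spaces.

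This improves the bound $\log N$ of Demeter and Di Plinio, proves their conjecture, and lowers the conjectured exponent $1/p'$ to the optimal value $1/2$.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Maximal directional singular integrals}
Let $m$ be a H\"ormander--Mikhlin multiplier on $\R$. Given $v\in S^1$, denote by $T_v$ the operator on $\R^2$ with symbol $m(\zeta\cdot v)$. For a set $\V\subset S^1$ of $N$ directions put
$$
T_\V f=\sup_{v\in\V}|T_vf|.
$$
When $m=\sign$ we write $H_\V$. This is the maximal directional Hilbert transform.

The norm of $H_\V$ grows with $N$ however the directions are placed. By the theorem of Karagulyan \cite{K} and its extension by {\L}aba, Marinelli and Pramanik \cite{LMP}, every $\V$ satisfies
\begin{equation}\label{lower}
\|H_\V\|_{2\to2,\infty}\gtrsim\sqrt{\log N},\qquad \|H_\V\|_{p\to p}\gtrsim_p\sqrt{\log N},\quad 1<p<\infty.
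\end{equation}
Demeter \cite{D} proved that $\|T_\V\|_{2\to2}\lesssim\log N$, which is attained for equispaced directions. The main theorem of Demeter and Di Plinio \cite{DDP} is
\begin{equation}\label{old}
\|T_\V\|_{p\to p}\lesssim p\log N,\qquad 2<p<\infty.
\end{equation}
The same paper conjectures that
\begin{equation}\label{conj}
\|T_\V\|_{2\to2,\infty}\lesssim\sqrt{\log N}(\log\log N)^C,\qquad
\|T_\V\|_{p\to p}\lesssim_p(\log N)^{\frac1{p'}}(\log\log N)^{C_p}
\end{equation}
for $2<p<\infty$, and expresses the belief that the exponent $1/p'$ is the right one.

Improvements of \eqref{old} have required structure on $\V$ or on the kernel. The order $\sqrt{\log N}$ is known for lacunary sets \cite{DDP}, for lacunary sets of finite order \cite{DP1,ADP}, and for single scale kernels (see \cite{DGTZ}). For Vargas sets, such as equispaced ones, \cite{DDP} gives \eqref{conj} for $H_\V$, with $C=6$. The recent survey \cite[\S4]{DP2} records \eqref{old} as the bound available for arbitrary sets. It also lists the weak type bound $\sqrt{\log N}$ as open even for the Hilbert transform.

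\subsection{Notation}
We assume that $N\ge4$ and that $|m^{(j)}(a)|\lesssim_j|a|^{-j}$ for all $j\geq 0$. Logarithms are in base $2$. Points of the plane are $x=(x_1,x_2)$, frequencies are $(\xi,\eta)$, and
$$
\theta=-\xi/\eta,\qquad w=2^{-k}\quad(k\in\Z).
$$
The center of an interval $J$ is $c_J$. The letter $\Lambda$ denotes a dyadic number $\ge1$. No implicit constant depends on $\V$.

\subsection{The main results}
\begin{theorem}\label{thmH}
For every set $\V$ of $N$ directions,
$$
\|H_\V\|_{2\to2,\infty}\sim\sqrt{\log N},\qquad \|H_\V\|_{p\to p}\sim_p\sqrt{\log N},\quad 2<p<\infty.
$$
\end{theorem}

\begin{theorem}\label{thmT}
For every H\"ormander--Mikhlin multiplier $m$, every set $\V$ of $N$ directions and every $2<p<\infty$,
$$
\|T_\V\|_{2\to2,\infty}\lesssim\sqrt{\log N\log\log N},\qquad \|T_\V\|_{p\to p}\lesssim_p\sqrt{\log N\log\log N}.
$$
\end{theorem}

The lower bounds in Theorem \ref{thmH} are \eqref{lower}, so only the upper bounds need proof. Theorem \ref{thmT} contains \eqref{conj}, and its power of $\log N$ cannot be lowered. We do not know whether the iterated logarithm in it is necessary.

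\subsection{The methods and the plan of the paper}
We estimate the adjoint of the linearized operator on bounded functions supported in a set $E$. The square of its $L^2$ norm is expanded and ordered by eccentricity, as in the argument of Kolmogorov, Seliverstov and Plessner \cite[Ch.~XIII]{Z}. Before expanding, we sort the terms by density, following C.~Fefferman \cite{F} and Lacey and Thiele \cite{LT}. The part of density $\delta$ gains a factor of about $\delta^{1/2}$ in $L^2$, and lives on a set of measure $O(\delta^{-1-\eps}|E|)$. This use of an exceptional set to reach all $p>2$ is due to Bateman and Thiele \cite{BT}.

Section 2 contains the covering lemma and an entropy inequality. The latter is a dual form of the Chang--Wilson--Wolff argument \cite{CWW}, as used in \cite{GHS,D}. Section 3 reduces both theorems to model sums similar to those of \cite{LL,DDP}. Section 4 proves a localized version of the single annulus theorem of Lacey and Li \cite{LL}.

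In Section 5 we cut the dyadic tree of directions into the heavy paths of Sleator and Tarjan \cite{ST}. Each direction meets at most $1+\log N$ of them. This replaces the Vargas hypothesis and gives Theorem \ref{thmT}. In Section 6 we apply the same estimate to blocks of paths whose size depends only on $\delta$. For the Hilbert transform distinct blocks are almost orthogonal, and Theorem \ref{thmH} follows. A tree of directions with nearly unbranched paths also appears in the recent work \cite{O} on Lipschitz vector fields, whose results are not used here.

\section{Dense parallelograms and two square function estimates}

From now on $\V$ is a set of at most $N$ real slopes. We fix a bounded set $E\subset\R^2$ of positive measure and a measurable partition $E=\bigcup_{u\in\V}E_u$. For $A\subset E$ and an interval $J$, put $A_J=A\cap\bigcup_{u\in J}E_u$.

\subsection{A covering lemma}
Each bounded interval $J$ defines a norm
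$$
\|z\|_J=\sup_{u\in J}|z_2-uz_1|=|z_2-c_Jz_1|+\tfrac12|J||z_1|,
$$
which increases with $J$. Its open balls $B_J(x,r)$ are parallelograms of area $4r^2/|J|$. We call $B=B_J(x,r)$ \emph{$(A,\delta)$-dense} if $|A_J\cap B|>\delta|B|$. Let $\Omega_\delta(A)$ be the union of all such balls, over all $J$. Note that $\Omega_1(A)=\emptyset$.

The next lemma is proved in \cite{BT} for one-variable fields, by the method of C\'ordoba and R.~Fefferman \cite{CF}. We repeat the argument to show that the field plays no role.

\begin{lemma}\label{cover}
For $0<\delta\le1$ and $\eps>0$ we have $|\Omega_\delta(A)|\lesssim_\eps\delta^{-1-\eps}|A|$.
\end{lemma}

\begin{proof}
It suffices to treat finitely many dense balls. Order them by decreasing $\lambda=r/|J|$. Call two balls \emph{related} if they meet and their intervals meet. Keep a ball of radius $r$ if the radii of the previously kept balls related to it add up to less than $r$. Let $S$ be the sum of the areas of the kept balls.

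Let $B$ be discarded and $z\in B$. For an earlier related $B'=B_{J'}(x',r')$ set
$$
\widetilde B'=x'+\{(t,y):|t|\le6\lambda',\ |y-c_{J'}t|\le r'\}.
$$
Over the horizontal projection of $B$, the center lines of $B$ and $B'$ stay within $3(r+r')$ of each other. Hence the vertical line through $z$ meets $\widetilde B'$ in a segment of length $2r'$ lying within $4(r+r')$ of $z$. Either some kept $B'$ of this kind has $r'\ge r$, or all have $r'<r$ and their radii add up to at least $r$. In both cases the vertical maximal function of $\sum_{\rm kept}\one_{\widetilde B'}$ is at least $1/8$ at $z$. Thus the union of all the balls has measure $O(S)$.

Put $h=\sum_{\rm kept}\one_{A_J\cap B}$ and let $s\ge2$ be an integer. Then $\int h^s\le s!\sum|B_1\cap\dots\cap B_s|$, where each $B_{i+1}$ either equals $B_i$ or is earlier and related to it. The summand is at most $8\lambda_1r_s$. For fixed $B_i$, the possible radii $r_{i+1}$ add up to at most $2r_i$. Therefore $\int h^s\lesssim_sS$, and
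$$
\delta S\le\int_Ah\lesssim_s|A|^{1/s'}S^{1/s}.
$$
Taking $s$ large finishes the proof.
\end{proof}

Define
$$
\rho^\delta_{J,A}(x)=\sup\big\{(r-\|x-x'\|_{J'})_+:\ J'\subseteq J,\ B_{J'}(x',r)\text{ is $(A,\delta)$-dense}\big\},
$$
with $\sup\emptyset=0$, and write $\rho^\delta_J=\rho^\delta_{J,E}$. This function is $1$-Lipschitz in $x_2$, increases with $J$, and decreases with $\delta$. Moreover
\begin{align}
\rho^\delta_{J,A}(x)\le4w&\implies B_{J'}(x,r)\text{ is not $(A,\delta)$-dense if }J'\subseteq J,\ r>4w,\label{light}\\
\rho^\delta_{J,A}(x)>4w&\implies B_J(x,tw)\subset\Omega_{\delta/t^2}(A_J)\text{ for all }t\ge1.\label{heavy}
\end{align}
The first implication is immediate. For the second, dilate by $t$ a dense ball that witnesses the hypothesis.

\subsection{Vertical square functions}
Let $\psi$ be smooth, of mean zero and supported in $[-1,1]$. Let $P_k$ be convolution in $x_2$ with $2^k\psi(2^k\cdot)$. Let $\A_k$ be the average over the centered vertical segment of length $16w$. For an open set $U$ put
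$$
U^{[k]}=\{x:\ x+\{0\}\times[-w,w]\subset U\}.
$$

\begin{lemma}\label{entropy}
If $|g|\le\one_A$, $0<\lambda\le1$ and $U\subseteq\R^2$ is open, then
$$
\sum_k\int_{U^{[k]}}\frac{|P_kg|^2}{\A_k\one_A+\lambda}\lesssim|A\cap U|\log\frac2\lambda.
$$
\end{lemma}

\begin{proof}
Replacing $g$ by $g\one_U$, we may take $U=\R^2$. We may also assume $g\ge0$ and work on one vertical line. Let $\mathbb E_j$ be the conditional expectation at scale $2^{-j}$ of a dyadic grid, and $\Delta_j=\mathbb E_{j+1}-\mathbb E_j$. The function $\Psi(t)=(t+\lambda)\ln(1+t/\lambda)-t$ is nonnegative on $[0,\infty)$, vanishes at $0$, and has $\Psi''(t)=1/(t+\lambda)$. Since $|\Delta_jg|\le\mathbb E_jg$, Taylor's formula gives
\begin{equation}\label{mart}
\sum_j\int\frac{|\Delta_jg|^2}{\mathbb E_jg+\lambda}\le4\sum_j\int\big[\Psi(\mathbb E_{j+1}g)-\Psi(\mathbb E_jg)\big]\le4\Psi(1)|A|\lesssim|A|\log\frac2\lambda.
\end{equation}
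Each $[y-w,y+w]$ lies in an interval $I$ of length $8w$ from one of three fixed shifted dyadic grids. In that grid, the smoothness and cancellation of $\psi$ give $|P_kg(y)|\lesssim\sum_{j\ge k-3}2^{k-j}\avg_I|\Delta_jg|$. By Cauchy--Schwarz,
$$
|P_kg(y)|^2\lesssim(\avg_Ig+\lambda)\sum_{j\ge k-3}2^{k-j}\avg_I\frac{|\Delta_jg|^2}{\mathbb E_jg+\lambda}.
$$
As $\avg_Ig\le2\A_k\one_A(y)$, the lemma follows from \eqref{mart}.
\end{proof}

\begin{lemma}\label{stopped}
Let the functions $g_u$ be bounded by $1$ and vanish off pairwise disjoint sets. Let $\rho_u\ge0$ be $1$-Lipschitz in $x_2$. Then $h_k=\sum_u\one_{\{\rho_u\le4w\}}P_kg_u$ satisfies, for every open $U$,
$$
\sum_k\int_{U^{[k]}}|h_k|^2\lesssim|U|.
$$
\end{lemma}

\begin{proof}
We may assume that all $g_u$ vanish off $U$. Put $g=\sum_ug_u$. Let $\rho=\rho_u$ where $g_u\ne0$, and $\rho=0$ elsewhere. By the Lipschitz condition,
$$
|h_k-P_k(g\one_{\{\rho\le4w\}})|\lesssim\A_k\one_{U\cap\{3w\le\rho\le5w\}}.
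$$
The sets on the right are disjoint as $k$ varies, so these errors contribute $O(|U|)$. The remaining inequality $\sum_k\|P_k(g\one_{\{\rho\le4w\}})\|_2^2\lesssim\|g\|_2^2$ is dual to a case of the classical maximal truncation estimate
$$
\Big\|\sup_K\Big|\sum_{k\le K}P_k^*f_k\Big|\Big\|_2^2\lesssim\sum_k\|f_k\|_2^2.\qedhere
$$
\end{proof}

\section{The model sums}

\subsection{Reduction to a localized $L^2$ estimate}
Let $\N=\log N$ if $m=\sign$, and $\N=\log N\log\log N$ otherwise. Write $D=-i\nabla$.

\begin{proposition}\label{local}
Let $|g_u|\le\one_{E_u}$ and $F=\sum_{u\in\V}m(D_1+uD_2)g_u$. For $0<\delta_0\le1$,
$$
\int_{\R^2\setminus\Omega_{\delta_0}(E)}|F|^2\lesssim\delta_0\log^2(2/\delta_0)\,\N|E|.
$$
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thmH} and \ref{thmT}, assuming Proposition \ref{local}]
After splitting the circle into four arcs and rotating, each direction has the form $\lambda(1,u)$ with $\frac12\le\lambda\le1$. We have $m(\lambda a)=m(a)-\int_\lambda^1am'(ta)\,\d t$, and the multipliers $am'(ta)$ obey uniform H\"ormander--Mikhlin bounds. They vanish if $m=\sign$. Since $L^{2,\infty}$ is normable, it suffices to bound $\sup_u|m(D_1+uD_2)f|$.

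After conjugating $m$, the function $F$ is the adjoint of a linearization of this operator, applied to a function bounded by $\one_E$. The case $\delta_0=1$ gives $\|F\|_2^2\lesssim\N|E|$. By duality this is the weak $(2,2)$ bound.

The sets $\Omega_{2^{-i}}(E)$, $i\geq 0$, increase from $\emptyset$ to $\R^2$. For $1<q<2$ and $\eps=\eps(q)$ small, H\"older's inequality and Lemma \ref{cover} give
$$
\|F\|_q\lesssim_q\sum_{i\ge0}\big(2^{i(1+\eps)}|E|\big)^{\frac1q-\frac12}(1+i)2^{-i/2}(\N|E|)^{\frac12}\lesssim_q\N^{\frac12}|E|^{\frac1q}.
$$
Restricted type interpolation and duality yield the $L^p$ bounds.
\end{proof}

\subsection{Removing the exceptional set}
Fix a large integer $M$, to be chosen below. We first show that
\begin{equation}\label{mdec}
m(a)=\sum_{\ell\in2^\Z}\kappa_\ell(\ell a),\qquad\kappa_\ell(a)=a^M\widehat{\beta_\ell}(a),
\end{equation}
where the $\beta_\ell$ are supported in $[-1,1]$ and have uniformly bounded derivatives of each order. Let $\sum_j\varphi(2^{-j}a)=1$ be a smooth partition of unity with $\varphi$ supported in $\frac12\le|a|\le2$. Write $m(a/\ell)\varphi(a)=a^M\widehat{\gamma_\ell}(a)$, so that the $\gamma_\ell$ are bounded in the Schwartz class. Use fixed cutoffs to split $\gamma_\ell=\sum_{i\ge0}\gamma_{\ell,i}$, with $\gamma_{\ell,i}$ supported in $[-2^i,2^i]$ and rapidly decaying in $i$. Then \eqref{mdec} holds with
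$$
\beta_\ell(t)=\sum_{i\geq 0}2^{i(1-M)}\gamma_{2^{-i}\ell,i}(2^it).
$$
If $m=\sign$, then $\kappa_\ell$ does not depend on $\ell$.

Next choose a real even $\psi_0\in C_0^\infty(-\frac12,\frac12)$ such that $\widehat{\psi_0}$ vanishes to order $M$ at the origin and $\int_0^\infty\widehat{\psi_0}(\tau)^2\,\d\tau/\tau=1$. The identity operator is then an integral of the operators $\sum_kP_k^2$, where $\widehat\psi=\widehat{\psi_0}(t\,\cdot)$ and $1\le t\le2$. It thus suffices to estimate, uniformly in $t$, the sum
\begin{equation}\label{Fsum}
\sum_{k,\ell,u}P_k\,\kappa_\ell\big(\ell(D_1+uD_2)\big)P_kg_u.
\end{equation}
We restrict $k$ and $\log(w/\ell)$ to $[-K,K]$. The truncated sums converge in $L^2$, and no estimate will depend on $K$.

Let $\Omega=\Omega_{\delta_0}(E)$. For each term let $I$ be the standard dyadic interval of length $w/\ell$ containing $u$, and put
$$
\rho^\Omega_I(x)=\inf_{z\notin\Omega}\|x-z\|_I.
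$$
This function is also $1$-Lipschitz in $x_2$ and increases with $I$. The kernel of $P_k\kappa_\ell(\ell(D_1+uD_2))$ is supported in $\{\|z\|_I\le2w\}$. We may therefore replace $P_kg_u$ by $\one_{\{\rho_I^\Omega\le4w\}}P_kg_u$ in \eqref{Fsum} without changing the sum outside $\Omega$. The modified sum will be estimated on all of $\R^2$.

\subsection{Passing to a dyadic grid}
Let $\G$ be a randomly shifted dyadic grid as in \cite{NTV}, dilated by a factor $t_0\in[1,2)$ with distribution $\d t_0/(t_0\ln2)$. For $G\ge0$,
$$
\mathbb E\sum_{J\in\G}G(c_J,|J|)=\frac1{\ln2}\int_0^\infty\!\!\int_\R G(c,t)\frac{\d c\,\d t}{t^2}.
$$
Take a smooth symmetric $\vartheta(\alpha,\beta)\ge0$, supported where one variable lies in $[-\frac38,-\frac18]$ and the other in $[\frac18,\frac38]$. By the last formula, it can be normalized so that
$$
\mathbb E\sum_{J\in\G}\vartheta\Big(\frac{u-c_J}{|J|},\frac{\theta-c_J}{|J|}\Big)=1,\qquad u\ne\theta.
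$$
Insert this identity and $\sum_j\varphi(2^{-j}w\eta)=1$ into the symbol of $P_k\kappa_\ell(\ell(D_1+uD_2))$. Define $s\in\Z$ by $w/\ell=2^s|J|/t_0$. For fixed $s,j,\G$ we obtain a finite sum
$$
\sum_k\sum_{J\in\G}\sum_{u\in\V\cap J}\Phi_{J,k,u}*\big(\one_{\{\rho_I^\Omega\le4w\}}P_kg_u\big),
$$
in which $I=I(J,u)$ does not depend on $k$. In the variables $\alpha=(u-c_J)/|J|$, $\beta=(\theta-c_J)/|J|$ and $\tau=w\eta$,
\begin{equation}\label{symbol}
\widehat{\Phi_{J,k,u}}=\vartheta(\alpha,\beta)\,\varphi(2^{-j}\tau)\,\widehat\psi(\tau)\,\kappa_\ell\big(t_02^{-s}\tau(\alpha-\beta)\big).
\end{equation}
Put $\Gamma=2^{|s|+|j|+2}$. Since $|j|+|j-s|\ge\frac12(|j|+|s|)$, the $C^{502}$ norm of \eqref{symbol} in $(\alpha,\beta,\tau)$ is $O(\Gamma^{C-M/2})$, with $C$ absolute. We divide out this factor and assume that the norm is at most $1$.

\emph{From now on, implicit constants may include a factor $\Gamma^C$, with $C$ absolute.} Such factors are summable in $s$ and $j$ once $M$ is large.

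Finally we sort by density. For $\delta\in\{1,\frac12,\frac14,\dots\}$ define
\begin{equation}\label{model}
\begin{gathered}
\chi_{J,k,u}=\one_{\{\rho^\Omega_I\le4w\}}\one_{\{\rho_J^\delta\le4w<\rho_J^{\delta/2}\}},\\
F^\delta_k=\sum_J\sum_{u\in\V\cap J}\Phi_{J,k,u}*(\chi_{J,k,u}P_kg_u).
\end{gathered}
\end{equation}
As $\delta$ varies, the second factors in $\chi_{J,k,u}$ add up to $1$ whenever $|E_J|>0$. Since $I$ meets $J$ and $|J|\le\Gamma|I|$, we have $B_I(x,5w)\subset B_J(x,15\Gamma w)$. By \eqref{heavy}, it follows that $\chi_{J,k,u}=0$ if $\delta\ge450\Gamma^2\delta_0$. The frequency supports of the $F_k^\delta$ have bounded overlap in $k$. Summing over $\delta$, we see that Proposition \ref{local} follows from the next statement.

\begin{proposition}\label{main}
We have $\sum_k\|F_k^\delta\|_2^2\lesssim\delta\log^2(2/\delta)\,\N|E|$.
\end{proposition}

\section{Trees and a single annulus estimate}

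In this section $k$ is fixed. It is convenient to allow several slopes to be treated as one.

\subsection{Colored sums}
We are given finitely many \emph{colors} $c$, each with a \emph{cell} $e(c)\in\G$. For $J\in\G$ with $J\supsetneq e(c)$ we have a kernel $\Phi_{J,c}$. Its symbol, as a function of the variables $(\beta,\tau)$ attached to $J$, is assumed to satisfy the following.
\begin{itemize}
\item[(K1)] It has $C^{500}$ norm $O(1)$. It is supported where $\Gamma^{-1}\le|\tau|\le\Gamma$ and $\theta$ is interior to the child of $J$ not containing $e(c)$.
\item[(K2)] If $e(c),e(c')\subseteq J'\subsetneq J$, then the symbol of $\Phi_{J,c}-\Phi_{J,c'}$ has $C^{500}$ norm $O(|J'|/|J|)$.
\end{itemize}
This section uses only $300$ of these derivatives. They show that
$$
\Phi_{J,c}(z)=\frac{|J|}{w^2}\,\phi\Big(\frac{|J|z_1}w,\frac{z_2-c_Jz_1}w\Big),
$$
where $\phi$ and its derivatives of order at most $3$ are $O((1+|\cdot|)^{-300})$.

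A \emph{chain} is a finite set of nested intervals of $\G$ of consecutive generations. A \emph{source} is a pair $(x,c)$. The sources carry a measure $\mu$ with densities $\mu_c(x)\ge0$, and a function $b$. We put $a_c(x)=b(x,c)\mu_c(x)$. Each source \emph{uses} a possibly empty chain of intervals $J\supsetneq e(c)$. This chain depends measurably on $x$, and only finitely many intervals are used in all. The associated \emph{colored sum} is $F=\sum_JF_J$, where
$$
F_J=\sum_c\Phi_{J,c}*\big(a_c\one_{\{x:\,(x,c)\text{ uses }J\}}\big).
$$
We write $F_\C=\sum_{J\in\C}F_J$, and similarly $F_{\supseteq J}$ and $F_{\supsetneq J}$. The frequencies of $F_J$ satisfy $\theta\in J$. Hence $F_J$ and $F_{J'}$ are orthogonal unless $J$ and $J'$ are nested.

Let $\mu_J=\sum_{e(c)\subseteq J}\mu_c$ and
$$
d(x,J)=\sup_{J'\in\G,\ J'\subseteq J}\ \avg_{B_{J'}(x,3w)}\mu_{J'}.
$$
The sum has \emph{density at most $\delta$} if $d(x,J)\le\delta$ whenever some $(x,c)$ uses $J$.

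\subsection{The single tree estimate}
\begin{lemma}\label{tree}
Let $F$ have density at most $\delta$. Let $\C$ be a chain with smallest member $J_0$, and let $S$ be the set of sources that use a member of $\C$. Let $1<q<\infty$.
\begin{itemize}
\item[(i)] If $B=B_{J_0}(x_0,r)$ with $r\ge w$, then $\mu\{(x,c)\in S:x\in B\}\lesssim\delta|B|$.
\item[(ii)] $\|F_\C\|_q\lesssim_q\delta^{1/q'}\|b\|_{L^q(S,\mu)}$.
\item[(iii)] If a set $G$ misses $B_J(x,\Lambda w)$ whenever some $(x,c)$ uses $J\in\C$, then $\|F_\C\|_{L^q(G)}\lesssim_q\Lambda^{-100}\delta^{1/q'}\|b\|_{L^q(S,\mu)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $v\in J_0$ and use the coordinates $(z_1,z_2-vz_1)$. For $J\in\C$, call \emph{$J$-boxes} the rectangles of the lattice with sides $w/|J|$ and $w$. Any two boxes are nested or disjoint, and larger $J$ give shorter boxes. A $J$-box containing $x$ lies in $B_J(x,3w)$. For $(x,c)\in S$, let $J_1\subseteq J_2$ be the smallest and largest members of $\C$ that it uses. Let $R(x,c)$ be the $J_2$-box containing $x$. We claim that every box $R_0$ satisfies
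\begin{equation}\label{pack}
\mu\{(x,c)\in S:R(x,c)\subseteq R_0\}\lesssim\delta|R_0|.
\end{equation}

Let $\mathcal R$ consist of the boxes lying between some $R(x,c)$ and $R_0$. By the density assumption, $\int_R\mu_J\le36\delta|R|$ for each $J$-box $R\in\mathcal R$. Given a source counted in \eqref{pack}, take the smallest $R\in\mathcal R$ containing $x$. It is a $J$-box with $J\supseteq J_2\supset e(c)$, and one of its left and right halves is not in $\mathcal R$. These missing halves are pairwise disjoint. So the boxes $R$ that arise have total area at most $2|R_0|$. This proves \eqref{pack}, and (i) follows by covering $B$ with $J_0$-boxes.

For (ii) we may shorten the chain so that $J_0\supsetneq e(c_0)$ for some color $c_0$. Put $\Phi_{J_0}=0$, and $\Phi_J=\Phi_{J,c_0}$ for the other $J\in\C$. By (K1), $\widehat{\Phi_J}$ vanishes where $\theta=v$. Thus $\Phi_J$ has mean zero on each line of slope $v$. With $\widetilde\Phi(z)=\Phi(-z)$, define
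$$
\mathfrak Tf(z)=\sup_{J'\in\C}\ \sup_{|y|\le w}\Big|\sum_{J\in\C,\,J\subseteq J'}\widetilde\Phi_J*f(z_1,z_2+y)\Big|.
$$
This operator is bounded on $L^{q'}$. Indeed, on the line $z_2-vz_1=y_0$ the $\Phi_J$ are mean zero bumps at dyadic scales, with the common factor $w^{-1}(1+|y_0|/w)^{-2}$. The term $y=0$ is therefore controlled by the one-dimensional maximal truncation theorem and Minkowski's inequality in $y_0$. The same holds for $w\partial_2\Phi_J$, so the fundamental theorem of calculus takes care of the supremum in $y$.

Let $M_v$ be the strong maximal operator in our coordinates. For $(x,c)\in S$ and $z\in R(x,c)$ we have
\begin{equation}\label{cotlar}
\Big|\sum_{J_1\subseteq J\subseteq J_2}\widetilde\Phi_{J,c}*f(x)\Big|\lesssim\mathfrak Tf(z)+M_vf(z).
\end{equation}
To see this, replace $\Phi_{J,c}$ by $\Phi_J$. By (K2) the error is $O(\sum_J|J_1||J|^{-1}M_vf(z))$. Then move $x$ along slope $v$ to the vertical line through $z$. The error is now $O(\sum_J|J||J_2|^{-1}M_vf(z))$. What remains is at most $2\mathfrak Tf(z)$.

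Applying \eqref{pack} to the maximal boxes inside each level set of a function $\Psi\ge0$ gives
$$
\int_S\big(\inf_{R(x,c)}\Psi\big)^{q'}\d\mu\lesssim\delta\|\Psi\|_{q'}^{q'}.
$$
Take $\Psi=\mathfrak Tf+M_vf$. Then \eqref{cotlar} and H\"older's inequality bound $|\int F_\C f|$ as required in (ii).

In (iii) we are free to change the kernels inside $B_J(0,\Lambda w)$. Let $\omega_J$ be a smooth cutoff adapted to that ball, equal to $1$ on its half. Multiply $\Phi_{J,c}-\Phi_J$ by $1-\omega_J$. Write $\Phi_J=\partial_v\Xi_J$, where $\partial_v=\partial_1+v\partial_2$ and $\Xi_J$ decays at infinity, and replace $\Phi_J$ by $\partial_v((1-\omega_J)\Xi_J)$. The new kernels have the size, smoothness and cancellation used in the proof of (ii), with an extra factor $\Lambda^{-100}$.
\end{proof}

\subsection{Summing the trees}
\begin{lemma}\label{annulus}
If $F$ has density at most $\delta$, $|b|\le1$, and $\mu$ has finite total mass $\|\mu\|$, then $\|F\|_2^2\lesssim\delta\|\mu\|$.
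\end{lemma}

\begin{proof}
The function $d(x,J)$ increases with $J$, so sorting the terms by its dyadic size produces colored sums. By the triangle inequality, we may assume that $\delta/2<d(x,J)\le\delta$ whenever some $(x,c)$ uses $J$.

Let $\C$ be a chain with smallest member $J_0$. Let $B=B_{J_0}(x_0,w)$ and $\Lambda B=B_{J_0}(x_0,\Lambda w)$. Split the sources into those in $4\Lambda B$ and those in the dyadic shells around it. Lemma \ref{tree} then gives
\begin{equation}\label{loctree}
\|F_\C\|_{L^2(\Lambda B)}\lesssim\Lambda\delta|B|^{1/2}.
\end{equation}

For a source $(x,c)$, let $J_1$ be the smallest interval it uses. There is $J'\subseteq J_1$ such that $\mu_{J'}$ has average greater than $\delta/2$ on $B_{J'}(x,3w)$. The lengths of these $J'$ are bounded above and below. Among the pairs $(x,J')$ so obtained, select greedily by increasing $|J'|$ a maximal family $(x_T,J_T)$ for which the sets $B_T\times J_T$ are disjoint, where $B_T=B_{J_T}(x_T,3w)$. Then
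\begin{equation}\label{count}
\sum_T|B_T|\le2\|\mu\|/\delta.
\end{equation}
For each source there is a $T$ with $J_T\subseteq J_1$ and $\|x-x_T\|_{J_T}<6w$. Assign the source to the first such $T$. Write $F_J=F_J^0+\sum_TF_{T,J}$. Here $F_J^0$ comes from the sources with $J_1=J$, and $F_{T,J}$ from the sources of $T$ with $J_1\subsetneq J$.

Since only nested intervals interact,
$$
\|F\|_2^2\le2\operatorname{Re}\sum_J\langle F_J,F_{\supseteq J}\rangle.
$$
By \eqref{loctree} and the decay of the kernels, $|\widetilde\Phi_{J,c}*\overline{F_{\supseteq J}}|\lesssim\delta$ everywhere. Each source occurs in just one $F_J^0$, so these terms contribute $O(\delta\|\mu\|)$.

The frequencies of $F_{T,J}$ lie in the child of $J$ that misses $J_T$. Hence $F_{T,J}$ is orthogonal to $F_{J'}$ whenever $J_T\subseteq J'\subsetneq J$. With $F_T=\sum_JF_{T,J}$, we get
$$
\sum_J\langle F_{T,J},F_{\supseteq J}\rangle=\langle F_T,F_{\supseteq J_T}\rangle.
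$$
By Lemma \ref{tree}, the $L^2$ norm of $F_T$ is $O(\delta|B_T|^{1/2})$, and outside $\Lambda B_T$ it is smaller by a factor $\Lambda^{-100}$. Together with \eqref{loctree}, this bounds the last pairing by $O(\delta^2|B_T|)$. Now sum in $T$ using \eqref{count}.
\end{proof}

\section{Paths and blocks: Proof of Theorem \ref{thmT}}

\subsection{Paths}
Choose a scale of $\G$ below all lengths $|J|$ in \eqref{model}, so small that no interval of that scale contains two slopes. Call its intervals \emph{bottom intervals}. Let $\T$ be the forest of intervals of $\G$ that meet $\V$, lie above the bottom scale, and are no longer than the longest $J$ in \eqref{model}. Kernels not yet defined are set equal to zero. Put $n(J)=\#(\V\cap J)$.

Join each $J\in\T$ that has children in $\T$ to one child for which $n$ is largest. The resulting components are chains, which we call \emph{paths}. A \emph{block} is a union of paths that is connected in $\T$. The largest member of a path $\pi$ or a block $\B$ is denoted $J_\pi$ or $J_\B$. We write $E_\pi=E_{J_\pi}$ and $E_\B=E_{J_\B}$.

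A slope $u$ \emph{meets} $\pi$ if $u\in J_\pi$. Its \emph{exit} $e$ from $\pi$ is then the largest grid interval with $u\in e\subset J_\pi$ and $e\notin\pi$. Set
$$
\cost(\pi,u)=\log\big(n(J_\pi)/n(e)\big).
$$
The exit is either a bottom interval or the largest member of the next path. In the second case the cost is at least $1$. The costs telescope, so
\begin{equation}\label{kraft}
\sum_\pi\cost(\pi,u)\le\log N,\qquad\sum_\pi|E_\pi|\le(1+\log N)|E|.
\end{equation}

\subsection{Admissible sums}
An \emph{admissible sum} is a family $(F_k)$ of colored sums, with common colors and cells, such that:
\begin{itemize}
\item $a_c=P_kg_c$, where $|g_c|\le\one_{E_c}$ and the sets $E_c\subset E_{e(c)}$ are disjoint;
\item a source $(x,c)$ uses $J$ only if $\rho_J^\delta(x)\le4w<\rho_J^{\delta/2}(x)$.
\end{itemize}
The model sum \eqref{model} is admissible, with each slope as its own color and its bottom interval as its cell. Indeed, each source uses a chain because all the functions $\rho$ increase with $J$.

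Given weights $\varpi_c>0$ with $\sum_c\varpi_c\le1$, we take
\begin{equation}\label{mu}
\mu_c=\A_k\one_{E_c}+\delta\varpi_c,\qquad b=a_c/\mu_c.
\end{equation}
The dependence of $\mu$ and $b$ on $k$ is suppressed. Then $|b|\lesssim1$ and $\sum_c\mu_c\le2$. By \eqref{light} with $r=11w$, each $F_k$ has density $O(\delta)$. By Lemma \ref{entropy}, for every open $U$,
\begin{equation}\label{ent}
\sum_k\int_{\{x\in U^{[k]}\}}|b|^2\d\mu\lesssim\sum_c|E_c\cap U|\log\frac2{\delta\varpi_c}.
\end{equation}
The same holds when both sides are restricted to a subset of the colors.

We record two consequences of the geometry. The first is spatial. For a path $\pi$ put $U_{\pi,\Lambda}=\Omega_{\delta/(8\Lambda^2)}(E_\pi)$. By Lemma \ref{cover},
\begin{equation}\label{Usize}
|U_{\pi,\Lambda}|\lesssim\Lambda^4\delta^{-2}|E_\pi|.
\end{equation}
If $(x,c)$ uses $J\in\pi$, then \eqref{heavy} gives $B_J(x,\Lambda w)\subset U_{\pi,\Lambda}^{[k]}$. Let $S_\pi$ be the set of sources with $e(c)\subseteq J_\pi$. Lemma \ref{tree}(ii) and (iii) now yield
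\begin{equation}\label{pair}
|\langle F_{\pi,k},h\rangle|\lesssim\delta^{1/q'}\|b\|_{L^q(S_\pi,\mu)}\sum_\Lambda\Lambda^{-100}\|h\|_{L^{q'}(U_{\pi,\Lambda}^{[k]})}.
\end{equation}

The second concerns frequencies. Fix $J_*\in\T$. For each color there is at most one $J=J(c)\supsetneq J_*$ for which $\widehat{\Phi_{J,c}}$ can be nonzero at some $\theta\in J_*$. It is the smallest grid interval containing both $e(c)$ and $J_*$. Multiply this symbol by a smooth cutoff adapted to $2J_*$ and equal to $1$ on $J_*$, and expand it in a Fourier series. For $\theta\in J_*$ and $|\tau|\le\Gamma$ it equals $\sum_{\nu\in\Z^2}\gamma^\nu_{c,k}\mathsf e_\nu$, where
$$
\mathsf e_\nu=\exp i\Big(\nu_1\frac{\theta-c_{J_*}}{|J_*|}+\nu_2\frac\tau\Gamma\Big),\qquad|\gamma_{c,k}^\nu|\lesssim(1+|\nu|)^{-500}.
$$
Thus, if $G_k$ is a colored sum involving only intervals $J\subseteq J_*$, then
\begin{equation}\label{expand}
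\langle G_k,F_{\supsetneq J_*,k}\rangle=\sum_\nu\langle\overline{\mathsf e_\nu}(D)G_k,h_k^\nu\rangle,\qquad
h_k^\nu=\sum_c\gamma_{c,k}^\nu a_c\one_{\{(x,c)\text{ uses }J(c)\}}.
\end{equation}
The multiplier $\overline{\mathsf e_\nu}$ preserves $L^2$ norms. It multiplies the $C^{300}$ bounds for the kernels of $G_k$ by $O((1+|\nu|)^{300})$. Every estimate below is therefore summable in $\nu$, and we omit $\nu$ and $\mathsf e_\nu$ from the notation.

\subsection{The block estimate}
\begin{lemma}\label{block}
Let $(F_k)$ be an admissible sum that uses only intervals of a block $\B$. Let $Z\ge\log(2/\delta)$. Suppose that there are at most $2^Z$ colors, and that each slope meets at most $Z$ paths of $\B$. Then
$$
\sum_k\|F_k\|_2^2\lesssim\delta Z\log(2Z/\delta)\,|E_\B|.
$$
\end{lemma}

\begin{proof}
Discard the colors whose cells are not contained in $J_\B$, and take $\varpi_c=2^{-Z}$. The logarithms in \eqref{ent} are then at most $2Z$. Let $C$ be a bound for $|b|$. For $i\ge0$, let $\mu^i$ and $F_k^i$ be obtained by keeping only the sources with $C2^{-i-1}<|b|\le C2^{-i}$. By Lemma \ref{annulus} and \eqref{ent},
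$$
\sum_{i,k}\|F_k^i\|_2^2\lesssim\delta\sum_{i,k}4^{-i}\|\mu^i\|\lesssim\delta Z|E_\B|.
$$
Consequently, for any $i_0\geq 1$,
\begin{equation}\label{near}
\sum_k\sum_{|i-i'|\le i_0}|\langle F_k^i,F_k^{i'}\rangle|\lesssim i_0\,\delta Z|E_\B|.
\end{equation}

For the remaining pairs we expand by paths:
\begin{equation}\label{three}
\langle F_k^i,F_k^{i'}\rangle=\sum_{\pi\subset\B}\Big(\langle F_{\pi,k}^i,F_{\pi,k}^{i'}\rangle+\langle F_{\pi,k}^i,F_{\supsetneq J_\pi,k}^{i'}\rangle+\langle F_{\supsetneq J_\pi,k}^i,F_{\pi,k}^{i'}\rangle\Big).
\end{equation}
Define
$$
Y_{\pi,k}^i=4^{-i}\Big(\mu^i(S_\pi)+\sum_\Lambda\Lambda^{-100}\mu^i\{x\in U_{\pi,\Lambda}^{[k]}\}\Big).
$$
By \eqref{ent} and \eqref{Usize},
$$
\sum_{i,k,\pi}Y_{\pi,k}^i\lesssim Z\delta^{-2}\sum_{\pi\subset\B}|E_\pi|\le Z^2\delta^{-2}|E_\B|.
$$
For $q\in\{\frac32,3\}$, each of the three pairings in \eqref{three} is
\begin{equation}\label{holder}
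O\Big(2^{-i-i'}(4^iY_{\pi,k}^i)^{1/q}(4^{i'}Y_{\pi,k}^{i'})^{1/q'}\Big).
\end{equation}
For the first, use H\"older's inequality and Lemma \ref{tree}(ii). For the second, use \eqref{expand} and \eqref{pair}. Here $|h_k|\lesssim2^{-i'}\sum_c\mu_c^{i'}$ and $\sum_c\mu_c^{i'}\le2$, so that $\int_U|h_k|^{q'}\lesssim2^{-i'q'}\mu^{i'}\{x\in U\}$ for every set $U$. The third is symmetric to the second.

Choose $q=3$ if $i>i'$, and $q=\frac32$ if $i<i'$. Then \eqref{holder} is $O\big(2^{-|i-i'|/3}(Y_{\pi,k}^i+Y_{\pi,k}^{i'})\big)$. Hence the pairs with $|i-i'|>i_0$ contribute $O(2^{-i_0/3}Z^2\delta^{-2}|E_\B|)$. Combine this with \eqref{near} and take $i_0=3\log(2Z\delta^{-3})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main} for general $m$]
The connected components of $\T$ are blocks with disjoint largest members. Their contributions to $F_k^\delta$ are orthogonal. Lemma \ref{block} applies to each of them with $Z=\log N+\log(2/\delta)$, and gives
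\begin{equation}\label{general}
\sum_k\|F_k^\delta\|_2^2\lesssim\delta Z\log(2Z/\delta)|E|\lesssim\delta\log^2(2/\delta)\log N\log\log N\,|E|.
\end{equation}
This completes the proof of Theorem \ref{thmT}.
\end{proof}

\section{The Hilbert transform: Proof of Theorem \ref{thmH}}

Let $m=\sign$ and $L=\delta^{-10}$. If $L\ge\log N$, then $\log(2Z/\delta)\lesssim\log(2/\delta)$ in \eqref{general}, and Proposition \ref{main} follows. We therefore assume $L<\log N$.

Call a pair $(\pi,u)$ \emph{cheap} if $\cost(\pi,u)\le L$, and \emph{expensive} otherwise. The term $(J,u)$ of \eqref{model} inherits the type of $(\pi,u)$, where $\pi$ is the path containing $J$. This splits $F_k^\delta=F_k^{\rm ch}+F_k^{\rm ex}$. We shall show that
\begin{equation}\label{goal}
\sum_k\|F_k^{\rm ch}\|_2^2+\sum_k\|F_k^{\rm ex}\|_2^2\lesssim\delta\log(2/\delta)\log N\,|E|.
\end{equation}

\subsection{Two preliminary observations}
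The following is the only place where the choice $m=\sign$ matters. The derivation of \eqref{expand} applies to any selection of the terms $(J,u)$ of \eqref{model}, with each slope as its own color. In particular it applies to $F^{\rm ch}$ and $F^{\rm ex}$.

\begin{lemma}\label{short}
For $F^{\rm ch}$ or $F^{\rm ex}$ and any $J_*\in\T$, the functions in \eqref{expand} satisfy
$$
\sum_k\int_{U^{[k]}}|h_k^\nu|^2\lesssim(1+|\nu|)^{-1000}|U|\qquad\text{for every open }U.
$$
\end{lemma}

\begin{proof}
Since $\kappa_\ell$ does not depend on $\ell$, the symbol \eqref{symbol} does not depend on $k$. Neither, then, do the coefficients $\gamma_{u,k}^\nu$, and they can be absorbed into $g_u$. With $J=J(u)$ we have
$$
\chi_{J,k,u}=\one_{\{\max(\rho_I^\Omega,\,\rho_J^\delta)\le4w\}}-\one_{\{\max(\rho_I^\Omega,\,\rho_J^{\delta/2})\le4w\}}.
$$
Apply Lemma \ref{stopped} to each of the two terms.
\end{proof}

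Next we explain how to merge slopes. Let $\B$ be a block. Suppose that some slopes $u$ are assigned cells $e(u)\ni u$, and consider the terms $(J,u)$ of \eqref{model} with $J\in\B$ and $J\supsetneq e(u)$. Give two slopes the same color if they have the same cell $e$ and lie in the same standard dyadic interval of length $2^s|e|/t_0$. There are $O(\Gamma)$ colors per cell. For $J\supsetneq e$, the cutoff $\chi_{J,k,u}$ depends only on the color of $u$. If $e=[\alpha_e,\alpha_e+|e|)$ and $u\in e$, then
$$
\Phi_{J,k,u}=\Phi_{J,k,\alpha_e}+\int_0^1|e|\,(\partial_u\Phi_{J,k,\cdot})_{\alpha_e+t|e|}\,\one_{\{u>\alpha_e+t|e|\}}\,\d t.
$$
Both families of kernels on the right satisfy (K1) and (K2). For the second family this is because the symbols have norm $O(|e|/|J|)$. The indicator can be absorbed into $g_u$. So the terms considered form an admissible sum plus an average of admissible sums, all with the merged colors. By Minkowski's inequality we may treat them as a single admissible sum.

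\subsection{The cheap part}
Assign to each path the \emph{level} $\lfloor L^{-1}\log(N/n(J_\pi))\rfloor$. Let $\B$ range over the maximal blocks made of paths of a common level. Each slope meets at most $L$ paths of $\B$. Blocks of the same level have disjoint largest members, so
\begin{equation}\label{fewblocks}
\sum_\B|E_\B|\le2L^{-1}\log N\,|E|.
\end{equation}

An expensive exit leaves the block. Hence the paths of $\B$ that are cheap for $u$ form an initial segment of those that $u$ meets. If there are any, let $e(u)$ be the exit from the last one. The cheap terms of $\B$ are exactly the $(J,u)$ with $J\in\B$ and $J\supsetneq e(u)$. Since $n(e(u))\ge4^{-L}n(J_\B)$, there are at most $L4^L$ cells. After merging slopes, Lemma \ref{block} applies with $Z\lesssim L$. It gives
\begin{equation}\label{chdiag}
\sum_k\|F_{\B,k}^{\rm ch}\|_2^2\lesssim\delta L\log(2/\delta)|E_\B|.
\end{equation}

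Because only nested intervals interact,
\begin{equation}\label{chexp}
\|F_k^{\rm ch}\|_2^2=\sum_\B\|F_{\B,k}^{\rm ch}\|_2^2+2\operatorname{Re}\sum_\B\langle F_{\B,k}^{\rm ch},F_{\supsetneq J_\B,k}^{\rm ch}\rangle.
\end{equation}
Use \eqref{expand} with $J_*=J_\B$ in the last pairing. Put $U=\Omega_{\delta^3/8}(E_\B)$, so that $|U|\lesssim\delta^{-6}|E_\B|$. By \eqref{chdiag} and Lemma \ref{short},
$$
\sum_k|\langle F_{\B,k}^{\rm ch},h_k\one_{U^{[k]}}\rangle|\lesssim L^{1/2}\delta^{-3}|E_\B|=\delta^2L|E_\B|.
$$
The rest of $h_k$ vanishes on $U_{\pi,\Lambda}^{[k]}$ whenever $\pi\subset\B$ and $\Lambda\le1/\delta$. Apply \eqref{pair} with $q=2$ to each path, followed by \eqref{ent}, \eqref{Usize} and Lemma \ref{short}. This bounds its contribution by
$$
\sum_{\pi\subset\B}(L|E_\pi|)^{1/2}\sum_{\Lambda>1/\delta}\Lambda^{-98}\delta^{-1}|E_\pi|^{1/2}\lesssim L^{3/2}\delta^{97}|E_\B|\le\delta L|E_\B|.
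$$
Insert these estimates into \eqref{chexp} and use \eqref{fewblocks}. The first half of \eqref{goal} follows.

\subsection{The expensive part}
Now each path $\pi$ is treated as a block. Let $\V_\pi$ be the set of slopes that are expensive for $\pi$, and put
$$
A_\pi=\bigcup_{u\in\V_\pi}E_u,\qquad\En_\pi=\sum_{u\in\V_\pi}\cost(\pi,u)|E_u|.
$$
Then $|A_\pi|\le\En_\pi/L$, and $\sum_\pi\En_\pi\le\log N\,|E|$ by \eqref{kraft}. Take as the cell of $u\in\V_\pi$ its exit from $\pi$, and merge slopes. The exits are disjoint, so we may use the weights $\varpi_c=n(e(c))/(C\Gamma n(J_\pi))$. Since all costs exceed $L$,
\begin{equation}\label{exent}
\sum_c|E_c|\log\frac2{\delta^4\varpi_c}\lesssim\En_\pi.
\end{equation}
By Lemma \ref{tree}(ii) and \eqref{ent}, we get $\sum_k\|F_{\pi,k}^{\rm ex}\|_2^2\lesssim\delta\En_\pi$. This controls the diagonal terms in
$$
\|F_k^{\rm ex}\|_2^2=\sum_\pi\|F_{\pi,k}^{\rm ex}\|_2^2+2\operatorname{Re}\sum_\pi\langle F_{\pi,k}^{\rm ex},F_{\supsetneq J_\pi,k}^{\rm ex}\rangle.
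$$
In the last pairing use \eqref{expand} with $J_*=J_\pi$, and split $F_{\pi,k}^{\rm ex}=F_{\pi,k}'+F_{\pi,k}''$. In the first part a source $(x,c)$ keeps those $J$ for which $\rho_{J,A_\pi}^{\delta^4}(x)>4w$. In the second it keeps the others. Both parts are admissible, by monotonicity in $J$.

For $F'$, property \eqref{heavy} shows that \eqref{pair} holds with $\Omega_{\delta^4/(4\Lambda^2)}(A_\pi)$ in place of $U_{\pi,\Lambda}$. This set has measure $O(\Lambda^4\delta^{-8}|A_\pi|)$. By \eqref{exent} and Lemma \ref{short},
$$
\sum_k|\langle F_{\pi,k}',h_k\rangle|\lesssim\En_\pi^{1/2}\delta^{-4}|A_\pi|^{1/2}\le\delta^{-4}L^{-1/2}\En_\pi=\delta\En_\pi.
$$

For $F''$, replace $\delta$ by $\delta^4$ in \eqref{mu}. By \eqref{light} applied to $A_\pi$, the density is then $O(\delta^4)$. So \eqref{pair} with $q=2$ holds with the factor $\delta^2$ in place of $\delta^{1/2}$. Using \eqref{exent}, \eqref{Usize} and Lemma \ref{short}, we obtain
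$$
\sum_k|\langle F_{\pi,k}'',h_k\rangle|\lesssim\delta^2\En_\pi^{1/2}\delta^{-1}|E_\pi|^{1/2}\le\delta(\En_\pi+|E_\pi|).
$$
By \eqref{kraft}, the sum over $\pi$ of these bounds is $O(\delta\log N\,|E|)$. This proves \eqref{goal}, and with it Proposition \ref{main} and Theorem \ref{thmH}. \qed

\section{Final remarks}
The proof of Lemma \ref{short} uses only that $m(2a)=m(a)$. This property passes to the multipliers $am'(ta)$ of Section 3. The upper bounds of Theorem \ref{thmH} therefore hold for every H\"ormander--Mikhlin multiplier with this invariance.

For general $m$ the coefficients in \eqref{expand} depend on $k$, and Lemma \ref{short} is not available. We then have to apply Lemma \ref{block} to the whole tree, and the factor $i_0$ in \eqref{near} becomes the iterated logarithm of Theorem \ref{thmT}. Whether $\sqrt{\log N}$ is the correct order for every multiplier remains open.

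We have not tracked the dependence on $p$. In particular, our results do not contain the exponential integrability estimate that accompanies \eqref{old} in \cite{DDP}.

\end{document}
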